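\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}

\title{Minimal volumes and the gap of log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\G{\text{\bf G}}
\def\red{\text{\rm red}}
\def\eps{\varepsilon}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
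\numberwithin{equation}{section}

\begin{document}
\maketitle

How small can the volume of $K_X+B$ be, for a complex projective log canonical pair $(X,B)$ of general type? If $B$ has standard coefficients, there is a positive minimum in each dimension, by Hacon-M\textsuperscript{c}Kernan-Xu \cite[Theorem 1.3]{HMX}. Their proof does not say how the minimum depends on the dimension.

There are precise conjectures, all built from Sylvester's sequence. Koll\'ar proposed the extreme examples among pairs with standard coefficients \cite{Kollarlog}, Totaro did so for $B=0$ \cite{Totaro}, and Esser and Totaro did so for $B$ a nonzero reduced divisor \cite[Conjecture 2.2]{ET}. These examples have doubly exponentially small volume. For surfaces with $\lfloor B\rfloor\neq 0$, optimality was proved by Koll\'ar \cite{Kollarlog} and, for reduced $B$, by Liu and Shokurov \cite{LS}. Sylvester's sequence also appears in a local problem, Koll\'ar's {\it gap conjecture}, which predicts the largest log canonical threshold less than 1 in each dimension.

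In this paper, we show that the local problem determines the answer to the global one. Write $1-g_n$ for the largest log canonical threshold less than 1 in dimension $n+1$ (see section \ref{statements}). Write $v_n$ for the smallest volume of an $n$-dimensional pair with standard coefficients. We prove that
$$g_{n+1}/C\leq v_n^{1/n}\leq g_{n+1}$$
for a constant $C$ {\it independent of the dimension} (Theorem \ref{main}). There are similar estimates when $\lfloor B\rfloor\neq 0$ and when $B$ is reduced. All these invariants decay doubly exponentially, at a rate governed by a single real number. It follows that the gap conjecture is equivalent to the optimality of Esser-Totaro's examples up to a factor $C^n$, and also to the optimality of Koll\'ar's examples up to such a factor (Corollary \ref{equivalence}). In particular, Esser-Totaro's conjecture implies the gap conjecture in every dimension.

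We do not prove the exact conjectures. But we reduce Koll\'ar's conjectures on gaps and volumes, in all dimensions, to one sharp inequality in dimensions less than 30 (Theorem \ref{finite}).

The induction alternates between thresholds and volumes, as in \cite{HMX}. Its main point is that when $K_X+B$ has small volume, the cone over $X$ has large volume, after a suitable normalization. We bound the volume of the cone using Ambro-Ito's successive minima \cite{AI} and adjunction to log canonical centers, in the manner of Tsuji, Hacon-M\textsuperscript{c}Kernan and Takayama \cite{Takayama}. This shows that a nearly extreme pair has a divisor of very small log discrepancy. On that divisor, the induction can be carried out with almost no loss. Estimates at very general points are also central in the recent work on the index conjecture by OpenAI and by Hu-Liu-Shen (see \cite{HLS} and its references); we do not use those results.

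\section{Notation}
\label{notation}

Let $s_0,s_1,\ldots=2,3,7,43,\ldots$ be Sylvester's sequence, and let $t_n\coloneqq s_n-1$. Thus $t_0=1$ and $t_{n+1}=t_n(t_n+1)$. We have $t_{n+1}\geq 2^{2^n}$, and $t_n^{1/2^n}$ converges to a number $c_0\doteq 1.5979$.

We work over $\C$. See \cite{KM,Kollarsing} for klt, plt, dlt and lc pairs, for adjunction, and for inversion of adjunction. A coefficient is {\it standard} if it is 1 or $1-\frac1m$ for a positive integer $m$. We use the minimal model program (MMP) as established in \cite{BCHM}. We write $\mathbf{B}_+(D)$ for the augmented base locus of $D$. For $D$ big and $M$ nef on a variety of dimension $d$, we have the Khovanskii-Teissier inequality
\begin{equation}
\label{KT}
\vol(D)\,(M^d)^{d-1}\leq (D\cdot M^{d-1})^d.
\end{equation}

Let $(X,\Delta)$ be a projective lc pair of dimension $n\geq 1$ with standard coefficients and $\lfloor\Delta\rfloor=0$. Throughout, $N\coloneqq n+1$. An {\it orbifold divisor} is a $\Q$-divisor whose coefficient lies in $\frac1m\Z$ along each prime divisor where $\Delta$ has coefficient $1-\frac1m$. Let $\Cl(X,\Delta)$ be the group of orbifold divisors modulo linear equivalence. A {\it grading} is a finitely generated subgroup $A\subset \Cl(X,\Delta)$ of rank 1 that contains $K_X+\Delta$ and an ample class. Fix an ample $\Q$-divisor $L$ proportional to that class, or a positive real multiple of one. Define the {\it weight} of $a\in A$ by $a\equiv \wt(a)L$. Let $h$ be the smallest positive weight, and let $q\coloneqq |A_{\text{tors}}|/h$. For $a$ of positive weight,
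\begin{equation}
\label{order}
|A/\Z a|=q\wt(a).
\end{equation}

The {\it cone} is $Y\coloneqq \Spec R$, where $R\coloneqq\bigoplus_{a\in A}H^0(X,\lfloor a\rfloor)$. We recall its properties \cite{Watanabe}. (When $A$ has torsion, first pass to the abelian cover of $X$ defined by $A_{\text{tors}}$.) It is a normal variety of dimension $N$, with a faithful action of $\G\coloneqq\Hom(A,\C^*)$. We have $X=(Y-0)/\G$, and the invariant Weil divisors on $Y$ are the cones over orbifold divisors. The variety $Y-0$ is lc, and $K_Y$ is trivialized by a homogeneous form $\Omega$ of degree $-(K_X+\Delta)$.

Adding divisors $X_0$ at zero and $X_\infty$ at infinity to $Y-0$ gives a projective variety $P$. The general fiber of $P\to X$ is a disjoint union of copies of $\P^1$, and $(P,X_0+X_\infty)$ is lc. Let $M\coloneqq X_\infty/h$ and $M_0\coloneqq X_0/h$. Omitting pullbacks from the notation, we have
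\begin{equation}
\label{omega}
M-M_0\equiv L,\qquad \divv(\Omega)+X_0+X_\infty=\wt(K_X+\Delta)(M-M_0).
\end{equation}
The divisor $M$ comes from an ample divisor on $\overline{Y}\coloneqq Y\cup X_\infty$. The sections of $xM$ are the sums of homogeneous functions of weight at most $x$, and so $M^N=qL^n$.

A {\it graded pair} is a triple $(X,\Delta,A)$ as above with $K_X+\Delta$ ample. For a graded pair, we always normalize $L$ by $L^n=1$. Then
$$M^N=q,\qquad \eps\coloneqq\wt(K_X+\Delta)=\vol(K_X+\Delta)^{1/n}.$$
If $A$ is generated by $K_X+\Delta$, then $q=1/\eps$. So upper bounds for $q$ give lower bounds for the volume. Other gradings will arise by adjunction.

\section{Minimal volumes and gaps}
\label{statements}

A {\it threshold pair} is a projective lc pair $(X,\Delta+S)$ such that $(X,\Delta)$ is klt with standard coefficients, $S$ is an ample reduced $\Q$-Cartier divisor, and
$$K_X+\Delta+S\equiv eS$$
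for some $0<e<1$. For $n\geq 1$, let $g_n$ be the smallest value of $e$ in dimension $n$. The minimum exists by the global ACC theorem \cite[Theorem 1.5]{HMX}. Put $g_0\coloneqq 1/2$ and $G_n\coloneqq 1/g_n$. By looking at $\P^1$, we have $g_1=1/6$.

For $n\geq 1$, the number $1-g_n$ is the largest lc threshold less than 1 of a reduced $\Q$-Cartier divisor on an lc pair of dimension $n+1$ with standard coefficients. Indeed, this value occurs on the cone over a threshold pair, and Lemma \ref{gaps} excludes larger values. The {\it gap conjecture} says that $g_n=1/t_{n+1}$ for all $n$. See \cite[8.16]{Kollarpairs} for the case of smooth varieties, and \cite[section 8]{ET} for the corresponding prediction about Calabi--Yau pairs.

Let $v_n$ be the smallest volume of $K_X+B$ among projective lc pairs of dimension $n$ with standard coefficients and $K_X+B$ big. Put $v_0\coloneqq 1$. Let $v'_n$ be the minimum when $K_X+B$ is ample and $\lfloor B\rfloor\neq 0$. Let $v^{\red}_n$ be the minimum when in addition $B$ is reduced.

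\begin{theorem}
\label{main}
There are real numbers $C\geq 1$ and $c\geq c_0$ such that, for every $n\geq 1$,
\begin{align*}
C^{-n}g_{n+1}^n&\leq v_n\leq g_{n+1}^n,\\
C^{-n}g_n^n&\leq v'_n\leq g_n^n,\\
C^{-n}g_n^n&\leq v^{\red}_n\leq g_n^{n-1},\\
c^{-2^{n+1}}&\leq g_n\leq Cc^{-2^{n+1}}.
\end{align*}
Moreover, $v_n>1/2^{n2^{n+14}}$.
\end{theorem}

In particular, $\log(1/v_n^{\red})$ is asymptotic to $n2^{n+1}\log c$. For comparison, Koll\'ar conjectured that $v_n=1/t_{n+2}^n$ and $v'_n=1/t_{n+1}^n$. Esser-Totaro's pair of dimension $n\geq 2$ has volume between $1/t_{n+1}^n$ and $5/t_{n+1}^n$ \cite[Theorem 2.1]{ET}.

\begin{corollary}
\label{equivalence}
The following are equivalent.
\begin{enumerate}
\item The gap conjecture holds in every dimension.
\item $c=c_0$.
\item There is a constant $C$ such that $v_n\geq C^{-n}/t_{n+2}^n$ for all $n$.
\item There is a constant $C$ such that, for all $n\geq 2$, the volume of Esser-Totaro's pair is at most $C^nv_n^{\red}$.
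\end{enumerate}
\end{corollary}

Statement (3) would also make Totaro's klt varieties with ample canonical class optimal up to a factor $C^n$, since their volume is asymptotic to $2^{2n+2}/t_{n+2}^n$ \cite[Theorem 2.1]{Totaro}. We prove the theorem and corollary in section \ref{asymptotics}. Sylvester's recurrence enters through the following familiar construction.

\begin{lemma}
\label{greedy}
For $n\geq 0$, we have $G_{n+1}\geq G_n(G_n+1)$. In particular, $G_n\geq t_{n+1}$.
\end{lemma}

\begin{proof}
We can assume that $n\geq 1$. Take a threshold pair with $e=g_n$, and let $f$ be the section defining $S$. Let $X^+$ be the projective cone $\Proj\big(\bigoplus_j H^0(X,jS)\big)[z]$, let $\Delta^+$ be the cone over $\Delta$, and let $m\coloneqq\lfloor G_n\rfloor+1$. Since $(X,\Delta)$ is a klt Fano pair, $(X^+,\Delta^++(1-\frac1m)\{z=0\})$ is klt. Adding $S^+\coloneqq\{z=f\}\cong X$ gives an lc pair, by inversion of adjunction. Its log canonical class is $(e-\frac1m)S^+$, and $0<e-\frac1m\leq 1/(G_n(G_n+1))$.
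\end{proof}

\section{Adjunction lemmas}

The arguments in this section are standard; compare \cite{HMX}. We include them to keep track of the constants.

\begin{lemma}
\label{gaps}
Let $n\geq 0$. Let $(X,B)$ be an lc pair with $B=\Delta+\sum b_iS_i$, where $\Delta$ has standard coefficients, the $S_i$ are nonzero reduced divisors, and $1-g_n<b_i<1$. Let $S\coloneqq\sum S_i$.
\begin{enumerate}
\item If $X$ is projective of dimension at most $n$ and $K_X+B\equiv 0$, then $S=0$.
\item If $\dim X\leq n+1$ and the $S_i$ are $\Q$-Cartier, then $(X,\Delta+S)$ is lc.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are clear for $n=0$. All nonzero coefficients of $B$ are at least $1/2$, and $b_i>1/2$. So adjunction to a component of $\lfloor B\rfloor$ gives a pair of the same form: the different has a coefficient $1-(1-b_i)/m$ along each divisor contained in $S_i$, and standard coefficients elsewhere.

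We first deduce (2) from (1). Increase the $b_i$ linearly towards 1, and suppose that the pair ceases to be lc before they arrive. Take a $\Q$-factorial dlt modification at the last lc value. The pullback of $S$ then has a nonzero exceptional part. By the negativity lemma, there is an exceptional divisor such that the strict transform of $S$ is nonzero on the general fiber of that divisor over $X$. Adjunction to this fiber contradicts (1).

Next, we deduce (1) from both statements for $n-1$. Suppose that $S\neq 0$. Pass to a $\Q$-factorial dlt model, and run a $(K_X+B-\delta S)$-MMP for a small $\delta>0$. It ends with a Mori fiber space on which $S$ is relatively ample. By induction, the base is a point. Also, $\lfloor B\rfloor=0$ on this model. For $n\geq 2$, that follows by adjunction and induction; for $n=1$, it follows from $\deg B=2$. So $(X,\Delta)$ is klt. By (2) for $n-1$, $(X,\Delta+S)$ is a threshold pair. It has $e<g_n$, a contradiction.
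\end{proof}

\begin{lemma}
\label{mori}
Let $(W,\Gamma)$ be a log smooth projective pair of dimension $n\geq 1$ with standard coefficients and $K_W+\Gamma$ big. Let $0\neq S\leq\lfloor\Gamma\rfloor$ be a reduced divisor, and let $e$ be the largest number such that $K_W+\Gamma-eS$ is pseudo-effective. Then $e\geq g_n$.

If $e<g_{n-1}$, then there is a birational contraction $W\dashrightarrow X'$, with $X'$ $\Q$-factorial of Picard number 1, that contracts $\lfloor\Gamma\rfloor-S$ and takes $(W,\Gamma)$ to a threshold pair $(X',\Delta'+S')$ with $K_{X'}+\Delta'+S'\equiv eS'$.
\end{lemma}

\begin{proof}
It suffices to prove the second statement. For $e<\tau<g_{n-1}$, a $(K_W+\Gamma-\tau S)$-MMP ends with a Mori fiber space $X'$. There is a number $e'\in[e,\tau)$ such that $K_{X'}+\Gamma'-e'S'$ is numerically trivial on the fibers. By Lemma \ref{gaps}(2), $(X',\Gamma')$ is lc. As in the previous proof, the base is a point and $\lfloor\Gamma'\rfloor=S'$. By global ACC, $e'=e$ when $\tau$ is close enough to $e$.
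\end{proof}

\begin{lemma}
\label{pyramid}
Let $(W,\Gamma)$ be a log smooth projective pair of dimension $d\geq 1$ with standard coefficients. Call a component $S$ of $\lfloor\Gamma\rfloor$ {\em good} if $K_W+\Gamma\sim_{\Q}H_0+E$, where $H_0$ is nef, $H_0|_S$ is big, and $E$ is effective and does not contain $S$.
\begin{enumerate}
\item If $S$ is good, $H$ is nef, and $K_W+\Gamma+H-\tau S$ is pseudo-effective with $\tau>0$, then $\vol(K_W+\Gamma+H)\geq \tau v_{d-1}$.
\item If $K_W+\Gamma$ is big, then every effective divisor of positive Iitaka dimension supported on $\lfloor\Gamma\rfloor$ has a good component.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we can assume that $H$ is a general effective ample $\Q$-divisor, by continuity of the volume. Let $W'$ be a minimal model for $D\coloneqq K_W+\Gamma+H$, and mark pushforwards with primes. The divisor $S$ is not contracted. By the negativity lemma, $H'_0|_{S'}$ is big. So $(K_{W'}+\Gamma')|_{S'}$ is big, and it is the log canonical class of an lc pair with standard coefficients. Since $D'$ is nef,
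$$\vol(D)=(D')^d\geq\tau\,(D')^{d-1}\cdot S'\geq\tau v_{d-1}.$$

For (2), the derivative of the volume at $K_W+\Gamma$ is a linear function on divisor classes. Its value on a prime divisor is nonnegative, and is positive exactly when that divisor is not contained in $\mathbf{B}_+(K_W+\Gamma)$ \cite{BFJ}. So it is positive on a divisor of positive Iitaka dimension, and hence on one of its components. That component is good, with $H_0$ ample.
\end{proof}

Applying Lemmas \ref{mori} and \ref{pyramid} on a log resolution gives that
\begin{equation}
\label{boundary}
v_n^{\red}\geq v'_n\geq g_nv_{n-1}.
\end{equation}

\begin{lemma}
\label{subadjunction}
Let $(X,B)$ be a projective pair with $B$ effective, and let $M$ be nef and big. Let $Z$ be a subvariety of dimension $d\geq 1$ that is not contained in $B$, in $\mathbf{B}_+(M)$, or in the singular locus. Let $D$ be an effective $\Q$-Cartier $\Q$-divisor such that $(X,D)$ is lc at the generic point of $Z$, with $Z$ an lc center. On the normalization $Z^\nu$, let $\Gamma$ be the sum of the prime divisors that map into the non-klt locus of $(X,B)$. Then
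$$(K_{Z^\nu}+\Gamma)\cdot M^{d-1}\leq (K_X+B+D)\cdot M^{d-1}\cdot Z.$$
\end{lemma}

\begin{proof}
After an arbitrarily small perturbation of $D$, there is a unique lc place $E$ over the generic point of $Z$. Kawamata's subadjunction formula \cite[sections 8.4--8.7]{Kollaradj} gives that
$$(K_X+B+D)|_{Z^\nu}\sim_{\Q}K_{Z^\nu}+B_Z+J.$$
Here $J$ is the pushforward of a nef class, and $B_Z\geq 0$ is the discriminant of $E\to Z^\nu$. It suffices to show that $B_Z\geq\Gamma$.

Work on a log resolution of $(X,B+D)$. Let $z$ be a general point of a component $Q$ of $\Gamma$, with image $x$ in $X$. By the connectedness theorem \cite[Theorem 5.48]{KM}, the union of the divisors with crepant coefficient at least 1 has connected fiber over $x$. That fiber meets such a divisor other than $E$, because $(X,B)$ is not klt at $x$. The fiber $E_z$ is open and closed in $E_x$, and so $E_z$ meets such a divisor $E'\neq E$. Since $E\cap E'$ does not dominate $Z$, some component of it maps onto $Q$. So the lc threshold over $Q$ is at most zero, which means that $Q$ has coefficient at least 1 in $B_Z$.
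\end{proof}

\section{A sharp inequality for threshold pairs}

\begin{theorem}
\label{slopes}
Let $(X,\Delta+S)$ be a threshold pair of dimension $n\geq 1$ with $e<g_{n-1}$. Let $A$ be a grading of $(X,\Delta)$ that contains $S$, and let $k\coloneqq|A/\Z S|$. Then
$$k\,S^n\leq \frac{G_{n-1}^2}{1-eG_{n-1}}.$$
\end{theorem}

The proof bounds a volume in terms of the slopes of a tangent sheaf. For the anticanonical volume of Fano varieties, such estimates are due to Ran and Clemens \cite{RC} and, using all the Harder-Narasimhan slopes, to Bie and Yu \cite{BY}. The last step follows Soundararajan's use of majorization for Egyptian fractions \cite{Sound}.

\begin{proof}
(Theorem \ref{slopes})
Take $L=S$, so that $q=k$ and $M^N=kS^n$. The cone $Y$ is klt. Let $f\in R$ define $S$, and let $F\equiv M$ be the closure of $\{f=1\}$ in $\overline{Y}$. The pair $(\overline{Y},X_\infty+F)$ is lc. On $Y$, this holds because $f$ is \'etale-locally a product over $\C^*$; at infinity, it follows from inversion of adjunction. By \eqref{omega}, $K_{\overline{Y}}+X_\infty+F\equiv eM$.

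Measure degrees of sheaves on $\overline{Y}$ against $M^n$, scaled so that $M$ has degree 1. Let $\mathcal{T}\coloneqq T_{\overline{Y}}(-\log X_\infty)$, and let $\mu_1\geq\cdots\geq\mu_N$ be its Harder-Narasimhan slopes, with multiplicity. Their sum is $1-e$.

Let $\mathcal{F}$ be a term of the Harder-Narasimhan filtration, of rank $d<N$, with $\mu_d>0$. We claim that
\begin{equation}
\label{partial}
\mu_1+\cdots+\mu_d\leq 1-g_{d-1}.
\end{equation}
Comparing slopes shows that the bracket $\Lambda^2\mathcal{F}\to\mathcal{T}/\mathcal{F}$ vanishes. So $\mathcal{F}$ defines a foliation, whose leaves are algebraic by the theorem of Bogomolov-McQuillan and Campana-P\u{a}un \cite[Theorem 1.1]{CP}. Choose a log resolution $W$ on which the leaves are the fibers of a morphism. Let $\Gamma$ be the sum of $X_\infty$, $F$ and the exceptional divisors. Then $K_W+\Gamma$ is big, and so is its restriction to a general fiber $Z$. The divisor $(\Gamma-F)|_Z$ supports the big divisor $M|_Z$, and hence it cannot be contracted. By Lemma \ref{mori}, $K_Z+(\Gamma-g_{d-1}F)|_Z$ is pseudo-effective.

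It follows from weak positivity that the canonical class of the foliation plus the horizontal part of $\Gamma-g_{d-1}F$ is pseudo-effective, up to divisors exceptional over $\overline{Y}$. See \cite[Proposition 4.1]{Druel} or the proof of \cite[Theorem 3.4]{CP}. Pushing forward, $-c_1(\mathcal{F})+(1-g_{d-1})M$ has nonnegative degree. That proves \eqref{partial}.

Since $1-e>1-g_{n-1}$, it follows from \eqref{partial} that all the $\mu_i$ are positive. We next show that
\begin{equation}
\label{wronskian}
M^N\mu_1\cdots\mu_N\leq 1.
\end{equation}
Take a homogeneous basis of the functions of weight at most $x$, with weights $a_1,\ldots,a_r$. As $x\to\infty$, we have $r\sim M^Nx^N/N!$ and $\sum a_i\sim rNx/(N+1)$. Logarithmic vector fields do not increase the order of a pole along $X_\infty$. So, outside codimension 2, taking logarithmic jets of high order gives a generically injective map from $\bigoplus O(-a_iM)$ to a sheaf filtered by symmetric powers of $\mathcal{T}^*$. The slopes of these symmetric powers are the numbers $-\sum\alpha_i\mu_i$ with $\alpha\in\Z_{\geq 0}^N$. Therefore, $\sum a_i$ is at least the sum of the $r$ smallest of the numbers $\sum\alpha_i\mu_i$. That sum is asymptotic to $rNy/(N+1)$, where $y^N/(N!\,\mu_1\cdots\mu_N)=r$. This proves \eqref{wronskian}.

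Finally, put $g_{-1}\coloneqq 1$, $w_d\coloneqq g_{d-2}-g_{d-1}$ for $1\leq d\leq n$, and $w_N\coloneqq g_{n-1}-e$. This is a decreasing sequence with sum $1-e$. Its partial sums dominate those of $(\mu_i)$ at the vertices of the Harder-Narasimhan polygon by \eqref{partial}, and hence everywhere by concavity. Thus $(w_i)$ majorizes $(\mu_i)$, and so $\prod\mu_i\geq\prod w_i$. By Lemma \ref{greedy}, $w_d\geq g_{d-1}/g_{d-2}$ for $d\leq n$. So $\prod\mu_i\geq g_{n-1}(g_{n-1}-e)$, and the theorem follows from \eqref{wronskian}.
\end{proof}

\begin{corollary}
\label{upper}
For $n\geq 1$, we have $v_{n-1}\leq g_n^{n-1}$, $v'_n\leq g_n^n$, and $v_n^{\red}\leq g_n^{n-1}$.
\end{corollary}

\begin{proof}
Take a threshold pair with $e=g_n$, and let $A$ be generated by $K_X+\Delta$ and $S$. By Theorem \ref{slopes} and Lemma \ref{greedy}, $kS^n\leq G_n$. Since $e$ is a positive weight, $e\geq 1/k$. So $S^n\leq 1$. The pair has volume $e^nS^n$, which gives the second inequality. Adjunction to a component of $S$ gives the first.

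For the third, normalize $X$ in a component of $\{f=1\}\subset Y$. This cover has degree at most $k$. Outside $S$, its ramification in codimension 1 is exactly that prescribed by $\Delta$. So $(X,\Delta+S)$ pulls back to a pair with nonzero reduced boundary and volume at most $ke^nS^n\leq e^{n-1}$.
\end{proof}

\section{Graded pairs with a small threshold}

Let $(X,\Delta,A)$ be a graded pair, and let $S$ be a prime divisor on a resolution $\pi\colon W\to X$. Write $a(S)$ for its log discrepancy, and define its {\it threshold} as
$$e(S)\coloneqq a(S)+\max\{\tau:\pi^*(K_X+\Delta)-\tau S\text{ is pseudo-effective}\}.$$
When some threshold is small, we can lower the dimension.

\begin{proposition}
\label{small}
Let $n\geq 2$, and let $T$ be a positive number with $v_{n-1}\geq T^{1-n}$. Let $(X,\Delta,A)$ be a graded pair of dimension $n$ with $\eps<1/T$. Suppose that some threshold $e=e(S)$ satisfies $e<g_{n-1}$ and $e^{n-1}<v'_{n-1}$. Then $e\geq g_n$, and
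$$q\leq\frac{\Phi}{e(1-\eps T)}.$$
Here either $\Phi=G_{n-1}^2/(1-eG_{n-1})$, or $\Phi$ is the invariant $q'$ of a graded pair of dimension $n-1$ with $\eps'\leq e$.
\end{proposition}

\begin{proof}
We can assume that $W$ is a log resolution. Let $\Gamma$ have coefficient 1 along $S$ and the $\pi$-exceptional divisors, and agree with $\Delta$ elsewhere. Then
$$K_W+\Gamma=\pi^*(K_X+\Delta)+\sum_{E\subset\lfloor\Gamma\rfloor}a(E)E.$$
So $e$ is the largest number such that $K_W+\Gamma-eS$ is pseudo-effective. Lemma \ref{mori} gives that $e\geq g_n$, and it gives a threshold pair $(X',\Delta'+S)$ of Picard number 1. Every prime divisor on $X'$ other than $S$ is a divisor on $X$, with the same coefficient.

We first find an effective divisor in $A$. Consider the homomorphism from $A$ to the finite group $\Cl(X'-S,\Delta')$. An element of the kernel, of weight $w\geq 0$, is represented by an orbifold divisor $D$ such that $\pi^*D$ is supported on $S$ and divisors exceptional over $X'$. These divisors are numerically independent, and so $w=0$ implies that $D=0$. Thus the kernel is infinite cyclic. Let $D$ represent its generator of weight $w>0$, and put
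$$\Theta\coloneqq\frac{\eps}{w}\pi^*D+\sum_{E\subset\lfloor\Gamma\rfloor}a(E)E\sim_{\Q}K_W+\Gamma.$$
The pushforward of $\Theta-eS$ to $X'$ is a numerically trivial multiple of $S$. So $\Theta-eS$ is exceptional over $X'$. It is also pseudo-effective, and hence it is effective. It follows that $D$ is effective, and that $D$ contains $S$ if $S$ is a divisor on $X$. Let $U$ be the affine variety $X-D$.

Next, we compactify $U$ by the single divisor $S$. The klt Calabi--Yau pair $(X',\Delta'+(1-e)S)$ is crepant to $(W,\Gamma-\Theta)$. Along the prime divisors of $U$, the coefficients of $\Gamma-\Theta$ are those of $\Delta$, which are nonnegative. So we can extract exactly those divisors of $U$ that are exceptional over $X'$, by a $\Q$-factorial model $X''\to X'$ \cite[Corollary 1.4.3]{BCHM}. Then $X''-S$ and $U$ are isomorphic in codimension 1, and so they have the same ring of functions. In particular, $S$ is big on $X''$. Its ample model $X^c$ exists by \cite{BCHM}, and $X^c-S=U$. Write $\Delta$ also for the closure of $\Delta|_U$ in $X^c$. The pair $(X^c,\Delta+(1-e)S)$ is klt Calabi--Yau. By Lemma \ref{gaps}(2), $(X^c,\Delta+S)$ is a threshold pair.

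Since this pair is lc, its pluricanonical forms have at most logarithmic poles along the components of $D$. So they are sections of multiples of $K_X+\Delta+D\equiv(\eps+w)L$. Define $\nu>0$ by $S^n=\nu^{n-1}$ on $X^c$. Comparing volumes gives that
\begin{equation}
\label{compare}
\eps+w\geq e\nu^{(n-1)/n}\geq e\min(1,\nu).
\end{equation}

The kernel of $A\to\Cl(U,\Delta)$ contains $D$ and lies in the kernel considered above. So it is $\Z D$, and the image has order $k\coloneqq qw$ by \eqref{order}. The inverse image $A^c$ of this finite group in $\Cl(X^c,\Delta)$ is a grading, with $|A^c/\Z S|=k$.

Suppose that $\nu\geq 1$. Then $k\leq G_{n-1}^2/(1-eG_{n-1})$ by Theorem \ref{slopes}. By Corollary \ref{upper}, $e\geq g_n\geq 1/T$. So \eqref{compare} gives that $w\geq e(1-\eps T)$, and the bound for $q=k/w$ follows.

Suppose that $\nu<1$. Let $\Delta_S$ be the different on the normalization of $S$. Its log canonical class is ample, with volume $(e\nu)^{n-1}<v'_{n-1}$. So $\lfloor\Delta_S\rfloor=0$ and $e\nu\geq 1/T$. The first fact means that $(X^c,\Delta+S)$ is plt in codimension 2. Since $S$ is Cohen-Macaulay \cite[Corollary 5.25]{KM}, it follows that $S$ is normal. By the local description of plt surface pairs as cyclic quotients, restriction gives a homomorphism $A^c\to\Cl(S,\Delta_S)$.

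This homomorphism is injective. Indeed, its kernel is torsion. A class of prime order defines a connected crepant cyclic cover of $(X^c,\Delta)$. The inverse image of $S$ is connected because it is ample, and normal by the argument just given. So it is irreducible, and the class remains nontrivial on $S$.

Thus $(S,\Delta_S,A^c)$ is a graded pair, in which $S|_S$ has weight $\nu$. It has $\eps'=e\nu$, and $k=q'\nu$ by \eqref{order}. By \eqref{compare}, $w\geq e\nu(1-\eps T)$. So $q=k/w\leq q'/(e(1-\eps T))$.
\end{proof}

\section{The Seshadri constant of the cone}

Although $M^N=q$ can be enormous, $M$ is never very positive in all directions at once.

\begin{proposition}
\label{seshadri}
For a graded pair with $\eps\leq 1/(8N^3)$, the Seshadri constant of $M$ at a very general point of $Y$ is at most $8N^3$.
\end{proposition}

We use a well-known property of a subvariety of an algebraic torus. Its {\it Gauss map} sends a smooth point to the tangent space, translated to the identity. The components of the general fiber are open subsets of cosets of one subtorus. Indeed, in logarithmic coordinates the fibers are linear \cite[(2.10)]{GH}. Being algebraic, they are open in cosets of subtori, and there are only countably many subtori.

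It follows that an open subset $V^\circ$ of a torus, if it is of log general type, has log canonical volume at least 1. To see this, we can fill in the part of the complement of codimension at least 2. Then $V^\circ$ is the complement of a hypersurface, and so it is a closed subvariety of a torus of one higher dimension. It is not covered by cosets of positive dimension, and so its Gauss map is generically finite. That map is given by logarithmic forms of top degree.

\begin{proof}
(Proposition \ref{seshadri})
Let $\lambda$ be the Seshadri constant, and take $x>2N/\lambda$ with $xM$ a $\Q$-divisor. By Kawamata-Viehweg vanishing on a log resolution of $P$, the sections of $K+\lceil xM\rceil$ separate any two very general points. By \eqref{omega}, these sections have the form $\psi\Omega$, where $\psi\in R$ has all weights less than $x+\eps$. So there is a finite set $\Psi$ of homogeneous functions of weight less than $x+\eps$ that separates very general points of $Y$.

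Choose algebraically independent elements $\varphi_1,\ldots,\varphi_N$ of $\Psi$. Their Jacobian $J\coloneqq d\varphi_1\wedge\cdots\wedge d\varphi_N/\Omega$ is an element of $R$ of weight $\eps+\sum\wt(\varphi_i)$. Add $J$ to $\Psi$, and put
$$y\coloneqq 2N(x+\eps)+2\eps.$$
We will show that $y\geq 1/N$. Letting $x$ tend to $2N/\lambda$ then gives that $4N^2/\lambda\geq 1/(2N)$, which is the proposition.

Let $D$ be the orbifold divisor of $J\varphi_1\cdots\varphi_N$, which has weight at most $y$, and let $U\coloneqq X-D$. Over $U$, the derivations $\partial/\partial\varphi_i$ are regular on $Y$. By Zariski's lemma on derivations, $Y$ is smooth there and $(\varphi_i)$ is an \'etale map to $(\C^*)^N$. An automorphism over an \'etale map that fixes a point is the identity, and so $\G$ acts freely over $U$. Thus $U$ misses $\Delta$, and it is \'etale over the torus $T_0\coloneqq(\C^*)^N/\G$. Since $(X,\Delta)$ is lc and $K_X+\Delta$ is ample, $U$ is of log general type.

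The Laurent monomials of degree zero in $\Psi$ map $X$ birationally to a subvariety of a torus. For $\psi\in\Psi$, write
$$d\log\psi=\sum_i c_i(\psi)\,d\log\varphi_i.$$
The rational functions $c_i(\psi)$ on $X$ define the Gauss map of that subvariety. By Cramer's rule, $c_i(\psi)$ is the ratio of two homogeneous elements of $R$ of the same degree, with denominator $\psi J$. So it defines a pencil of orbifold divisors of weight at most $y$.

Let $V$ be the closure in $X$ of a component of a general Gauss fiber, and let $d\coloneqq\dim V$. At its generic point, $V$ is the transverse intersection of $n-d$ members of these pencils. By B\'ezout's inequality, $L^d\cdot V\leq y^{n-d}$. If $d=0$, then $y\geq 1$ and we are done.

Assume that $d>0$. Here $V$ is birational to a coset, which is finite over a coset in $T_0$. Since $V^\circ\coloneqq V\cap U$ is \'etale over the latter coset, it is an open subset of the former, by Zariski's main theorem. Also, $V^\circ$ is of log general type, being a component of a general fiber of a morphism from $U$ to a quotient of $T_0$. So its log canonical volume is at least 1.

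On the other hand, the support of $D$ lies in the non-klt locus of $(X,\Delta+D)$. Apply Lemma \ref{subadjunction} to this pair and the sum of the $n-d$ members above. It shows that the log canonical class of $V^\circ$ has $L$-degree at most
$$(\eps+y+(n-d)y)\,L^d\cdot V\leq Ny\,L^d\cdot V.$$
By \eqref{KT}, $1\leq (Ny)^d\,L^d\cdot V\leq(Ny)^n$. So $y\geq 1/N$.
\end{proof}

\section{Graded pairs with no small threshold}

Put $\Lambda\coloneqq(4N)^N$. The next result says that $q$ falls short of the rate of repeated squaring unless some threshold is small.

\begin{proposition}
\label{large}
Let $n\geq 2$. Let $T_1,\ldots,T_n\geq 2$ be real numbers such that $v_{d-1}\geq T_d^{1-d}$ for all $d$, $T_n\geq\Lambda^{24nN^2}$, and
$$T_{d+1}\geq\begin{cases}T_d^2&\text{if }d<30,\\ T_d^{2-1/(8d)}&\text{if }d\geq 30.\end{cases}$$
Let $(X,\Delta,A)$ be a graded pair of dimension $n$ with $\eps\leq T_n^{-5/4}$. If $e(S)\geq T_n^{-2/3}$ for every prime divisor $S$ over $X$, then
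$$q\leq T_n^{2-1/(8n)}.$$
\end{proposition}

We begin with a lower bound for the degree of an lc center in the cone.

\begin{lemma}
\label{center}
For a graded pair, let $Z\subset P$ be a subvariety of dimension $1\leq d\leq n$ through a very general point. Suppose that $Z$ is an lc center, at its generic point, of an effective $\Q$-Cartier $\Q$-divisor numerically equivalent to $\gamma M$. Then
$$(2\eps+\gamma)^d\,M^d\cdot Z\geq v_{d-1}.$$
The same holds on any finite cover of $P$ that is \'etale in codimension 1.
\end{lemma}

\begin{proof}
The proof is the same for a cover, and so we consider $P$. Let $\Sigma$ be the non-klt locus of $(P,X_0+X_\infty)$. Outside $\Sigma$, $P$ is klt with trivial canonical class, and hence canonical. So, on a log resolution, $\divv(\Omega)$ plus the reduced inverse image of $\Sigma$ is at least $\eps(M-M_0)$, by \eqref{omega}.

Since $Z$ contains a very general point, it is a general member of a family whose total space is generically finite over $P$. Let $(W,\Gamma)$ be the corresponding fiber of a log resolution of this family, with $\Gamma$ the reduced inverse image of $\Sigma$. Pull back $\Omega$ to the total space, divide by a local volume form on the base, and restrict to $W$. By the logarithmic ramification formula, the resulting form $\Omega_W$ satisfies
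\begin{equation}
\label{form}
\divv(\Omega_W)+\Gamma=\eps(M-M_0)+E
\end{equation}
with $E$ effective.

We claim that $\Gamma$ has a good component $S$ over $X_\infty$. If $Z\to X$ is generically finite, then $K_W+\Gamma\equiv\eps L+E$ is big, and we apply Lemma \ref{pyramid}(2) to $M$. Otherwise, the general fiber of $W$ over its image in $X$ consists of copies of $\P^1$, each meeting $\Gamma$ in two points. So $E$ has degree zero on these curves. A component $S$ over $X_\infty$ that meets them is then not contained in $E$, and $L|_S$ is big. That proves the claim.

The coefficient of $S$ in \eqref{form} is positive, and it is an integer. So $\eps M+E-S$ is effective, and hence $K_W+\Gamma+\eps M-S$ is pseudo-effective. By Lemma \ref{pyramid}(1),
$$\vol(K_W+\Gamma+\eps M)\geq v_{d-1}.$$
By Lemma \ref{subadjunction} and \eqref{omega}, $(K_W+\Gamma+\eps M)\cdot M^{d-1}\leq(2\eps+\gamma)M^d\cdot Z$. Now use \eqref{KT}.
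\end{proof}

We recall the successive minima $\lambda_1\geq\cdots\geq\lambda_N$ of $M$ on $\overline{Y}$. For a very general point $x$, let $B_x(t)$ be the intersection of all effective divisors $D\sim_{\Q}M$ with $\mult_xD>t$. (Rescale $M$ if necessary to make it a $\Q$-divisor.) Then $\lambda_i$ is the smallest $t$ for which $B_x(t)$ has codimension less than $i$ at $x$. We use three facts from \cite[Theorem 0.3 and sections 2--3]{AI}. First, $\lambda_N$ is the Seshadri constant. Second,
\begin{equation}
\label{minkowski}
q\leq N!\,\lambda_1\cdots\lambda_N.
\end{equation}
Third, by the differentiation argument of Ein-K\"uchle-Lazarsfeld \cite{EKL}, each component $Z$ of $B_x(t)$ through $x$ satisfies
\begin{equation}
\label{differentiate}
\mult_ZD\geq\mult_xD-t
\end{equation}
for every effective $D\sim_{\Q}M$.

\begin{proof}
(Proposition \ref{large})
Put $u_0\coloneqq\Lambda$ and $u_d\coloneqq\Lambda^{d+1}T_d^{1+1/(6d^2)}$ for $1\leq d\leq n$. Then $u_d\geq 2u_{d-1}$ and $\eps\leq 1/u_n$. We have
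\begin{equation}
\label{products}
u_0\cdots u_{d-1}\leq\Lambda^{d^2}T_d^{1+1/(6d)}.
\end{equation}
This is immediate for $d\leq 3$. For larger $d$, it follows by induction from the inequality
$$2+\frac{d+1}{6d^2}\leq\rho\Big(1+\frac{1}{6(d+1)}\Big),$$
which holds with $\rho=2$ for $d\geq 3$ and with $\rho=2-1/(8d)$ for $d\geq 30$.

We first show by induction that $\lambda_{N-d}\leq u_d$ for $0\leq d\leq n-1$. The case $d=0$ follows from Proposition \ref{seshadri}. Let $1\leq d\leq n$ and $j\coloneqq N-d$. (We allow $d=n$ for use below.) Assume the bounds for $\lambda_{j+1},\ldots,\lambda_N$. If $\lambda_j\leq 2\lambda_{j+1}$, then $\lambda_j\leq u_d$. So suppose that $\lambda_j>2\lambda_{j+1}$. Choose $t$ with $\lambda_{j+1}<t<\lambda_j/2$, and let $Z$ be a component of $B_x(t)$ through $x$ of codimension $j$.

For $i\leq j$, we have $t+\lambda_i/2<\lambda_i$. So we can choose effective divisors $D_1,\ldots,D_j\sim_{\Q}M$ that meet properly at $x$, with $\mult_xD_i>t+\lambda_i/2$. By \eqref{differentiate}, $\mult_ZD_i>\lambda_i/2$. B\'ezout's inequality and \eqref{minkowski} give that
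$$M^d\cdot Z\leq\frac{2^jq}{\lambda_1\cdots\lambda_j}\leq 2^NN!\,u_0\cdots u_{d-1}.$$
Since $2N\cdot 2^NN!\leq\Lambda$, it follows from \eqref{products} that every $\gamma$ as in Lemma \ref{center} satisfies
\begin{equation}
\label{cost}
2\eps+\gamma\geq 2N/u_d.
\end{equation}
The linear system from which $D_j$ was chosen has base locus $Z$ near the generic point of $Z$, and normalized multiplicity more than $\lambda_j/2$ along $Z$. So we can take $\gamma\leq 2j/\lambda_j$. Since $j\leq n$ and $\eps\leq 1/u_d$, we conclude that $\lambda_j\leq u_d$.

It remains to prove a better bound for the first minimum:
\begin{equation}
\label{first}
\lambda_1\leq\Lambda^NT_n^{1-1/(3n)}.
\end{equation}
Indeed, \eqref{minkowski}, \eqref{products} and \eqref{first} give that $q\leq\Lambda^{N^2}T_n^{2-1/(6n)}\leq T_n^{2-1/(8n)}$.

If $\lambda_1\leq 2\lambda_2$, then \eqref{first} follows from $\lambda_2\leq u_{n-1}$. So suppose that $\lambda_1>2\lambda_2$, and take $t$, $Z$ and $D_1$ as above, with $j=1$. The divisor $D_1$ has multiplicity more than $\lambda_1/2>t$ at a very general point $z$ of $Z$. So $B_z(t)$ is contained in $D_1$. It has codimension 1 at $z$, and hence it agrees with $Z$ near $z$. Thus exactly one of the divisors $Z$ passes through a very general point. So these divisors are the fibers of a $\G$-equivariant rational map from $\overline{Y}$ to a smooth projective curve $B$. (This argument is in the spirit of Hwang and Keum \cite{HK}.)

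Suppose that $B$ has positive genus. A connected \'etale cover $B'\to B$ of degree $\ell$ induces a cover of $P$ that is \'etale in codimension 1. On it, $Z$ splits into $\ell$ fibers $Z_1,\ldots,Z_\ell$ over $B'$. Here $\sum Z_i-(\ell-1)Z_1$ is $\Q$-linearly equivalent to an effective divisor, as it comes from a divisor of positive degree on $B'$. Using the pullback of $D_1$, we can therefore apply Lemma \ref{center} to $Z_1$ with $\gamma\leq 2/((\ell-1)\lambda_1)$. For large $\ell$, that contradicts \eqref{cost} with $d=n$.

So $B=\P^1$. The image of $\G$ in $PGL(2)$ either lies in a torus or is a Klein four-group. In both cases, there is a homogeneous rational function $\varphi$ on $Y$ that comes from a map $B\to\P^1$ of degree 1 or 2. After inverting $\varphi$ if necessary, its weight is nonnegative. Then its divisor of zeros on $\overline{Y}$ is the cone over an effective orbifold divisor $D$ on $X$, and this cone is linearly equivalent to $Z$ or $2Z$. Since $D_1\geq(\lambda_1/2)Z$, taking homogeneous components of functions shows that $L-(\lambda_1/4)D$ is pseudo-effective. Also, there is a nonconstant rational function on $X$ with poles only along $D$, namely $\psi/\varphi^m$ for a suitable $m>0$ and $\psi\in R$.

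Let $\pi\colon W\to X$ be a log resolution of $(X,\Delta+D)$. Let $\Gamma$ have coefficient 1 along $D$ and the exceptional divisors, and agree with $\Delta$ elsewhere. Then $K_W+\Gamma\geq\pi^*(K_X+\Delta)$ is big, and $\pi_*\Gamma\leq\Delta+D$. By Lemma \ref{pyramid}(2), $\lfloor\Gamma\rfloor$ has a good component $S$. Since $K_W+\Gamma-e(S)S$ is pseudo-effective, Lemma \ref{pyramid}(1) gives that
$$(\eps+4/\lambda_1)^n\geq\vol(K_W+\Gamma)\geq e(S)v_{n-1}\geq T_n^{-n+1/3}.$$
As $\eps\leq T_n^{-5/4}$, it follows that $\lambda_1\leq 5T_n^{1-1/(3n)}$. That proves \eqref{first}, and hence Proposition \ref{large}.
\end{proof}

\section{Asymptotics of the volume and the gap}
\label{asymptotics}

To check the hypothesis on $T_n$ in Proposition \ref{large}, we use that
\begin{equation}
\label{numerics}
\log_2\Lambda^{24nN^2}=24nN^3\log_2(4N)\leq\begin{cases}2^{n+12}&\text{for all }n\geq 2,\\ 2^n&\text{for }n\geq 30.\end{cases}
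\end{equation}
(The ratio of the left side to $2^n$ is largest at $n=5$, where it is about $3714$, and it decreases from there on. At $n=30$, it is about $0.14$.)

\begin{proof}
(Theorem \ref{main})
Define $T_1\coloneqq 2^{2^{13}}$ and
$$T_{n+1}\coloneqq\begin{cases}2T_n^2&\text{if }n<30,\\ \max\big(T_n^{2-1/(8n)},\,(1+2^{-n})T_nG_n\big)&\text{if }n\geq 30.\end{cases}$$
We prove the following statement by induction on $n\geq 1$:
\begin{equation}
\label{induction}
\text{every graded pair of dimension $n$ with $\eps\leq T_{n+1}^{-2/3}$ has $q\leq T_{n+1}$.}
\end{equation}

We first observe that \eqref{induction} implies that $v_n\geq T_{n+1}^{-n}$. Given an lc pair of general type with standard coefficients, take a log resolution, with the exceptional divisors in the reduced boundary. Replace each coefficient 1 by $1-\frac1m$ for a large $m$, and pass to the canonical model. This does not increase the volume. It gives a graded pair with $q=1/\eps$, to which we apply \eqref{induction}. By Corollary \ref{upper}, it also follows that $G_{n+1}\leq T_{n+1}$.

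For $n=1$, \eqref{induction} is vacuous, since $v_1=1/42$. Let $n\geq 2$, and assume \eqref{induction} in lower dimensions. We have $T_n\geq 2^{2^{n+12}}$ for $n<30$, and $T_n\geq G_n\geq 2^{2^n}$ in general. By \eqref{numerics}, the numbers $T_1,\ldots,T_n$ satisfy the hypotheses of Proposition \ref{large}. Take a graded pair of dimension $n$ with $\eps\leq T_{n+1}^{-2/3}\leq T_n^{-5/4}$. If all its thresholds are at least $T_n^{-2/3}$, that proposition gives that $q\leq T_{n+1}$.

Otherwise, some threshold $e$ is less than $T_n^{-2/3}<1/T_{n-1}$. By \eqref{boundary}, $v'_{n-1}\geq T_{n-1}^{1-n}$, and so Proposition \ref{small} applies with $T=T_n$. Using that $G_{n-1}^2\leq T_n$ in its first case and the induction in its second, we have $\Phi\leq T_n/(1-T_n^{-1/6})$. Therefore,
$$q\leq\frac{T_nG_n}{(1-T_n^{-1/6})(1-T_n^{-1/4})}\leq(1+2^{-n})T_nG_n\leq T_{n+1}.$$
That proves \eqref{induction}. Since $T_{n+1}\leq 2T_n^2$ for all $n$, we have $T_{n+1}<2^{2^{n+14}}$, which gives the explicit bound for $v_n$.

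The main point is that the ratios $r_n\coloneqq T_n/G_n$ are bounded. If $T_{n+1}$ were equal to $T_n^{2-1/(8n)}$ for all $n\geq 30$, then $2^{-n}\log T_n$ would tend to zero, because $\sum 1/n$ diverges. That contradicts $T_n\geq 2^{2^n}$. So, for some $n\geq 30$, the second term achieves the maximum. This condition means that
$$r_n\leq(1+2^{-n})T_n^{1/(8n)}.$$
Since $G_{n+1}\geq G_n^2$, it implies that
$$r_{n+1}\leq(1+2^{-n})r_n\leq 4T_n^{1/(8n)}\leq T_{n+1}^{1/(8(n+1))}.$$
So the second term achieves the maximum at $n+1$ as well, and hence from then on. Thus $r_{n+1}\leq(1+2^{-n})r_n$ for all large $n$, and the $r_n$ are bounded.

The lower bound for $v_n$ follows. Those for $v'_n$ and $v_n^{\red}$ then follow from \eqref{boundary}, and the upper bounds are Corollary \ref{upper}. Finally, after increasing $C$, we have
$$G_n^2\leq G_{n+1}\leq 2T_n^2\leq CG_n^2.$$
So $G_n^{1/2^{n+1}}$ increases and $(CG_n)^{1/2^{n+1}}$ decreases, to a common limit $c$. That gives the estimate for $g_n$. Lemma \ref{greedy} shows that $c\geq c_0$.
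\end{proof}

\begin{proof}
(Corollary \ref{equivalence})
By the lower bounds in Theorem \ref{main}, (1) implies (3) and (4). By the upper bounds, each of (3) and (4) implies (2). To show that (2) implies (1), let $\theta_n\coloneqq G_n/t_{n+1}\geq 1$. Lemma \ref{greedy} and the inequality of arithmetic and geometric means give that
$$\theta_{n+1}\geq\theta_n\,\frac{\theta_nt_{n+1}+1}{t_{n+1}+1}\geq\theta_n^{2-1/s_{n+1}}.$$
Since $\sum 1/s_n$ converges, if some $\theta_n$ is greater than 1, then $2^{-n}\log\theta_n$ stays bounded away from zero from then on. That would make $c>c_0$.
\end{proof}

\section{Reduction of Koll\'ar's conjectures to low dimensions}

Consider $n+2$ general hyperplanes in $\P^n$, with coefficients $1-\frac1{s_0},\ldots,1-\frac1{s_n}$ and $1-\frac1m$, where $m>t_{n+1}$. Graded by its whole orbifold class group, this pair has $\eps=\frac{1}{t_{n+1}}-\frac1m$ and $q=mt_{n+1}$. It achieves equality in the following strengthening of Koll\'ar's volume conjecture.

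\begin{conjecture}
\label{strong}
Every graded pair of dimension $n$ with $\eps\leq t_{n+2}^{-2/3}$ satisfies
$$q\leq\frac{t_{n+1}^2}{1-\eps t_{n+1}}.$$
\end{conjecture}

\begin{theorem}
\label{finite}
Suppose that Conjecture \ref{strong} holds in dimensions less than $30$. Then it holds in every dimension, and for all $n\geq 1$,
$$g_n=\frac1{t_{n+1}},\qquad v_n=\frac1{t_{n+2}^n},\qquad v'_n=\frac1{t_{n+1}^n}.$$
\end{theorem}

\begin{proof}
When $q=1/\eps$, the inequality in Conjecture \ref{strong} says that $\eps\geq 1/t_{n+2}$. So the conjecture in dimension $n$ implies that $v_n\geq t_{n+2}^{-n}$. By Corollary \ref{upper} and Lemma \ref{greedy}, equality holds and $g_{n+1}=1/t_{n+2}$. Then \eqref{boundary} and Corollary \ref{upper} give the value of $v'_{n+1}$. The values $g_1=v'_1=1/6$ are elementary.

It remains to prove the conjecture in a dimension $n\geq 30$, assuming it in lower dimensions. By \eqref{numerics}, the numbers $T_d\coloneqq t_{d+1}$ satisfy the hypotheses of Proposition \ref{large}. Take a graded pair with $\eps\leq t_{n+2}^{-2/3}$. If all its thresholds are at least $t_{n+1}^{-2/3}$, then $q\leq t_{n+1}^2$, as we want.

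Otherwise, Proposition \ref{small} applies, with $1/t_{n+1}\leq e<t_{n+1}^{-2/3}\leq 1/(2t_n)$. In both of its cases, $\Phi\leq t_n^2/(1-et_n)$. The function $e(1-et_n)$ is increasing on this range, and its value at $e=1/t_{n+1}$ is $t_n^2/t_{n+1}^2$. So $\Phi/e\leq t_{n+1}^2$, and hence $q\leq t_{n+1}^2/(1-\eps t_{n+1})$.
\end{proof}

\end{document}
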